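\documentclass[a4paper]{amsart}
\usepackage{amsrefs}
\usepackage{fullpage}
\usepackage{amssymb}

\title{The Tate spectral sequence for the integers \\
and for smooth proper schemes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{19D55, 14F30, 18G40}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\br}{br}
\DeclareMathOperator*{\Rlim}{Rlim}
\newcommand{\Fil}{\mathrm{Fil}}
\newcommand{\can}{\mathrm{can}}
\newcommand{\cris}{\mathrm{cris}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\bC}{\mathbb{C}}
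\newcommand{\bM}{\mathbb{M}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fN}{\mathfrak{N}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\longto}{\longrightarrow}

\begin{document}
\begin{abstract}
We determine all differentials in the integral circle Tate spectral
sequence for $THH(\bZ)$, and in its $p$-complete analogue for the ring
of integers $\cO_K$ of any $p$-adic field.  For a smooth proper scheme
over $\cO_K$ we show that the orders of the differentials on a de~Rham
class measure its ramification, its position relative to the Frobenius
translates of the Hodge filtration, or its Frobenius slope.  The classes
that lift rationally to $TP$ are exactly those that come from inertia
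invariants in $p$-adic \'etale cohomology.
\end{abstract}

\maketitle

\section{Introduction}

B\"okstedt and Madsen \cite{BM94}, \cite{BM95} calculated the $K$-theory
of the $p$-adic integers, for odd~$p$, by determining the mod~$p$ Tate
spectral sequences for the circle action on $THH(\bZ)$, and Rognes
\cite{Rog99} treated $p=2$.  For the integral spectral sequence
$$
\hat E^2_{*,*} = THH_*(\bZ)[t^{\pm1}] \Longrightarrow TP_*(\bZ) \,,
$$
where $THH_0(\bZ) = \bZ$, $THH_{2k-1}(\bZ) = \bZ/k$ and the other groups
vanish, only partial results were obtained \cite{Rog98}, \cite{Rog99}.
Helle and Rognes \cite{HR18}*{8.3} close their study of convergence by
pointing to this gap, and to the expectation, raised by Hesselholt's work
over finite fields \cite{Hes18}, that $TP(\bZ)$ should carry arithmetic
information.

We determine this spectral sequence.  By Theorem~\ref{thm:Z}, a class
$a t^n$ with $a \in \bZ$ survives the differentials $d^2, \dots, d^{2k}$
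if and only if $a$ is divisible by
$$
J(n,k) = \prod_p p^{b_p(n, \lfloor k/p \rfloor)} \,.
$$
For odd~$p$, the number $p^{b_p(n,j)}$ is the $p$-part of the common
denominator of the coefficients of $(\log(1+y)/y)^n$ in degrees
$\le (p-1)j$.  A different power series is used for $p=2$.  It follows
that Boardman's obstruction group $RE^\infty$ is $\hat\bZ/\bZ$ in each
nonzero even filtration of the bottom row, so that the integral spectral
sequence does not converge strongly.  Theorem~\ref{thm:OK} gives all
differentials for the ring of integers $\cO_K$ in any finite extension
$K$ of $\bQ_p$.

Our main general result explains what such differentials measure.
Let $X$ be smooth and proper over $\cO_K$.  The periodic cyclic homology
$HP_m(X_K)$ of the generic fiber is $D \otimes_{K_0} K$, where $D$ is the
Frobenius module associated to the crystalline representation
$$
V = \bigoplus_i H^{2i-m}_{\text{\'et}}(X_{\bar K}, \bQ_p(i)) \,.
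$$
For $0 \ne \alpha \in HP_m(X_K)$, let $p^{o_s(\alpha)} \alpha$ be the
smallest multiple of $\alpha$ that lifts to the $s$-th stage of the Tate
tower of $THH(X; \bZ_p)$.  We prove in Theorem~\ref{thm:growth} that
\begin{align*}
\limsup_s o_s(\alpha)/s &= 1 + \br(\alpha)
	&& \text{if $\alpha \notin D$,} \\
\limsup_s o_s(\alpha)/s &= p^{-j}
	&& \text{if $\alpha \in D$ and $j\ge1$ is minimal with
	$\varphi^{-j}\alpha \notin \Fil^0$,} \\
o_s(\alpha) &= \nu(\alpha) \log_p s + O(1)
	&& \text{otherwise.}
\end{align*}
Here $\br(\alpha)$ is the highest ramification break of the field of
definition of~$\alpha$, $\Fil^0$ refers to the Hodge filtration, and
$\nu(\alpha)$ is the highest Frobenius slope in~$\alpha$.  The left hand
sides only involve the circle action, and make no reference to the
cyclotomic Frobenius.  As a consequence, Theorem~\ref{thm:tate} shows that
the image of $TP_m(X; \bZ_p)[1/p]$ in $HP_m(X_K)$ is
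$D_{\cris}(V^{I_K})$, where $I_K$ is the inertia group.  For an abelian
variety with complex multiplication over a number field, the classes that
survive at almost all primes are precisely the linear combinations of
Hodge classes (Example~\ref{ex:CM}).

The closest earlier work is the following.  Hesselholt and Madsen
\cite{HM03} found the mod~$p$ differentials for local fields, in a
logarithmic setting and for odd~$p$.  Liu and Wang \cite{LW22} found the
mod~$p$ algebraic Tate differentials for every $\cO_K$, by descent along
$\bS \to \bS[z]$.  This descent is also used by Krause and Nikolaus
\cite{KN22}, and we borrow it.  Two-term complexes for the absolute
prismatic cohomology of $\cO_K$ appear in \cite{BL}, \cite{AKN} and
\cite{DZ}, and those of \cite{AKN} allow machine calculation in any finite
range.  Devalapurkar and Raksit \cite{DR} identified the abutment
$TP(\bZ)^\wedge_p$ with the Tate construction on the connective
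image-of-$J$ spectrum, for odd~$p$.  To our knowledge, neither the integral
differentials nor their asymptotics have been determined before.  On the
arithmetic side, the idea of measuring ramification by denominators in
$B_{\dR}^+$ is due to Colmez \cite{Col08}, and the link between logarithmic
growth and Frobenius slopes goes back to Dwork \cite{Dwo73}.  We do not
determine the additive extensions in $TP_*(\bZ)$, nor the differentials on
torsion classes when $X_K$ has positive dimension.

Sections~2 and~3 fix notation and collect the known results that we use.
Section~4 contains the main technical step, which says that survival in
the Tate spectral sequence can be tested after base change to a perfectoid
ring, up to a bounded power of~$p$.  We apply it to $\cO_K$, to $\bZ$ and
to smooth proper schemes in Sections~5, 6 and~7, and end with examples in
Section~8.

\section{Tate spectral sequences}

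Let $\bT$ be the circle group, with standard representation $\bC$.  Actions
on spectra are understood in the Borel sense.  A spectrum is \emph{even} if
its odd homotopy groups vanish.

\begin{definition}[\cite{GM95}]
For a bounded below spectrum $N$ with $\bT$-action and $s \in \bZ$, let
$$
F^s N = (S^{-s\bC} \wedge N)^{h\bT}
\qquad\text{and}\qquad
P^s N = N^{t\bT}/F^s N \simeq \Sigma^2 (S^{-s\bC} \wedge N)_{h\bT} \,.
$$
The sequence $\dots \to F^{s+1} N \to F^s N \to \cdots$ has trivial homotopy
limit, homotopy colimit $N^{t\bT}$, and cofibers
$F^s N/F^{s+1} N \simeq \Sigma^{-2s} N$.  Its spectral sequence is the
\emph{Tate spectral sequence}, with $\hat E^2_{*,*} = \pi_*(N)[t^{\pm1}]$
and $t$ in bidegree $(-2,0)$.  A class $x t^n$ \emph{survives $d^{2k}$} if
it lifts to $\pi_*(F^n N/F^{n+k+1} N)$.
\end{definition}

\begin{remark}
Up to indexing, the groups $\pi_* P^s N$ form the right couple of the
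Cartan--Eilenberg system of this sequence \cite{HR18}*{\S6, \S8}.  Only
finitely many of the cofibers contribute to a given group $\pi_m P^s N$.
The functor $P^s$ commutes with inverting~$p$, and with $p$-completed sums
of uniformly bounded below spectra.
\end{remark}

\begin{lemma} \label{lem:even}
If $N$ is an even spectrum with $\bT$-action, then $N^{h\bT}$ is even and
$\pi_* N^{h\bT} \to \pi_* N$ is surjective.  If, in addition, $N$ is bounded
below with torsion-free homotopy, then $P^s N$ is even with torsion-free
homotopy.
\end{lemma}

\begin{proof}
The spectral sequences are concentrated in even total degrees, and collapse.
\end{proof}

Fix a prime $p$ and a finite extension $K$ of $\bQ_p$, and let
$T = THH(\cO_K; \bZ_p)$.  By \cite{LM00}, $\pi_0 T = \cO_K$, the odd groups
$\pi_{2k-1} T$ are finite, and the remaining groups vanish.

\begin{lemma} \label{lem:finite}
Let $X$ be smooth and proper over $\cO_K$, and let $M = THH(X; \bZ_p)$.

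(a) Each $\pi_m P^s M$ is a finitely generated $\bZ_p$-module, and
$\pi_m P^s M[1/p] \cong HP_m(X_K)$ for $s$ large compared to $-m$.

(b) For such~$s$, let $\Lambda_s \subset HP_m(X_K)$ be the image of
$\pi_m P^s M$.  Then the image of $TP_m(X; \bZ_p) = \pi_m M^{t\bT}$ in
$HP_m(X_K)$ is $\bigcap_s \Lambda_s$.
\end{lemma}

\begin{proof}
The $T$-module $M$ is bounded below, and
$M \wedge_T \cO_K \simeq HH(X/\cO_K)$ has finitely generated total homotopy.
The Postnikov tower of $T$ shows that each $\pi_j M$ is finitely generated,
and that $M[1/p] \simeq HH(X_K/K)$.  The latter spectrum is bounded above,
which gives~(a).  Claim~(b) follows, since $M^{t\bT}$ is the homotopy limit
of the $P^s M$ and the groups $\pi_m P^s M$ are compact.
\end{proof}

\begin{definition}
For $0 \ne \alpha \in HP_m(X_K)$ and $s$ large, let
$$
o_s(\alpha) = \min \{ a \in \bZ \mid p^a \alpha \in \Lambda_s \} \,.
$$
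\end{definition}

The obstruction to lifting from $P^s M$ to $P^{s+1} M$ is the connecting
map that defines the differentials.  Thus $o_s(\alpha)$ records the
accumulated orders of the differentials on $\alpha$.

\section{Period rings}

From here on, smash products and sums of $T$-modules are implicitly
$p$-completed.  An \emph{isogeny} is a homomorphism whose kernel and cokernel
are annihilated by a power of~$p$.  The valuation $v_p$ has $v_p(p) = 1$.

Let $K_0 \subset K$ be the maximal unramified subfield, $e = [K:K_0]$,
$\varpi$ a uniformizer of $K$, and $E(z)$ its minimal polynomial over $K_0$.
Let $C$ be the completion of $\bar K$, let $G_K = \Gal(\bar K/K)$, and write
$$
A = A_{\inf}(\cO_C) \subset B = B_{\dR}^+ \,,
$$
with the usual surjection $\theta \colon B \to C$ and the Frobenius
automorphism $\varphi$ of~$A$.  Let $\epsilon$ be a compatible system of
primitive $p$-power roots of unity, and put
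$$
q = [\epsilon^{1/p}] \,, \qquad
\mu = q^p - 1 \,, \qquad
\xi = \mu/(q-1) \,, \qquad
\ell = \log(1+\mu)/\mu \in 1 + \xi B \,.
$$
Then $\xi$ generates the kernel of $\theta$, in $A$ and in $B$, and the
Galois group acts on $\log(1+\mu)$ by the cyclotomic character.  By Tate's
theorem \cite{Tat67}, $(B/\xi^k)^{G_K} = K$ for all $k\ge1$.  We embed
$\fS = \cO_{K_0}[[z]]$ in $A$, linearly over $\cO_{K_0}$, by
$z \mapsto [\varpi^\flat]$.  Then $\varphi(z) = z^p$, and $E$ generates
$\xi A$.

\begin{lemma} \label{lem:saturated}
Let $(R,x)$ be $(\fS, E)$, or $(\bZ_p[[x]], x)$ for a generator $x$ of
$\xi A$.  An element of $(R/x^k)[1/p] \subset B/\xi^k$ lies in $A/\xi^k$ if
and only if it lies in $R/x^k$.
\end{lemma}

\begin{proof}
The map $R/x \to \cO_C$ is injective with torsion-free cokernel.  By
induction on~$k$, so is $R/x^k \to A/\xi^k$.
\end{proof}

\begin{theorem}[\cite{Hes06}, \cite{BMS19}*{\S6, \S11}] \label{thm:bokstedt}
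Let $T' = THH(\cO_K/\bS[z]; \bZ_p)$, with $z \mapsto \varpi$, and let
$T_C = THH(\cO_C; \bZ_p)$.

(a) The map $T \to T_C$ of commutative ring spectra with $\bT$-action
factors through $T'$, and $\pi_* T' \to \pi_* T_C$ has the form
$\cO_K[u] \to \cO_C[u]$, with $|u| = 2$.

(b) $\pi_* T_C^{t\bT} = A[\sigma^{\pm1}]$ with $|\sigma| = 2$, and the
canonical map identifies $\pi_* T_C^{h\bT}$ with the $A$-subalgebra generated
by $\sigma^{-1}$ and $\xi\sigma$.  The cyclotomic Frobenius takes $\xi\sigma$
to $\sigma$, and $G_{\bQ_p}$ acts on $\mu\sigma$ by the cyclotomic character.
\end{theorem}

It follows that $\ell\sigma^{-1}$ is Galois invariant.  Reducing modulo $\xi$
shows that $\sigma^{-1}$ is detected by an element of $\bZ_p^\times t$, and
we rescale $\sigma$ so that it is detected by~$t$.  From now on $u$ denotes
$\xi\sigma \in \pi_2 T_C^{h\bT}$, as well as its image in $\pi_2 T_C$.
Lemma~\ref{lem:even} gives equivariant equivalences
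$S^{-s\bC} \wedge T_C \simeq \Sigma^{-2s} T_C$.  Hence, for a $T_C$-module
$N$ with $\bT$-action,
\begin{equation} \label{eq:thom}
\pi_m F^s N \cong \pi_{m+2s} N^{h\bT}
\qquad\text{and}\qquad
\pi_m P^s N \cong \pi_{m+2s} P^0 N \,,
\end{equation}
and the map $\pi_m F^s N \to \pi_m N^{t\bT}$ corresponds to
$\sigma^{-s} \cdot \can$.

Let $\cH$ be the ring of analytic functions on the open unit $z$-disc over
$K_0$.  Expansion in powers of $E$ maps $\cH$ to $B$.  The element
$\lambda = \prod_{j\ge1} \varphi^j(E/E(0))$ of $\cH$ becomes a unit in~$B$.

\begin{theorem}[\cite{Kis06}*{\S1.2, 2.1.5}, \cite{BMS18}*{4.4, 4.34}]
\label{thm:kisin}
Let $V$ be a crystalline representation of $G_K$, let $D = D_{\cris}(V)$ and
$D_K = D \otimes_{K_0} K = (V \otimes B[1/\xi])^{G_K}$.  Let $\fN$ be the
Frobenius pullback of the covariant Breuil--Kisin module of a stable lattice
in~$V$, and let $\bM = \fN \otimes_{\fS} A$.

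(a) $\fN$ is finite free over $\fS$, with an isomorphism
$\varphi^* \fN[1/\varphi(E)] \cong \fN[1/\varphi(E)]$.  There is a
$\varphi$-equivariant identification $\bM[1/p\mu] = V \otimes A[1/p\mu]$,
under which $\bM$ is $G_K$-stable and $\bM \otimes_A B = D \otimes_{K_0} B$.

(b) The last identification is induced by a $\varphi$-equivariant isomorphism
$$
\fN \otimes_{\fS} \cH[1/\lambda] \cong D \otimes_{K_0} \cH[1/\lambda] \,.
$$
For $j\ge1$, an element $\alpha \in D$, viewed as a meromorphic section of
$\fN$, is regular at the zeros of $\varphi^j(E)$ if and only if
$\varphi^{-j}\alpha \in \Fil^0 D_K$.
\end{theorem}

\begin{theorem}[cf.~\cite{BMS18}, \cite{BMS19}] \label{thm:BMS}
Let $X$ be smooth and proper over $\cO_K$, let
$M_C = THH(X_{\cO_C}; \bZ_p)$, and apply Theorem~\ref{thm:kisin} to the
crystalline representation
$V = \bigoplus_i H^{2i-m}_{\text{\'et}}(X_{\bar K}, \bQ_p(i))$.

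(a) For a suitable lattice there is an $A$-linear and $G_K$-equivariant
isogeny $\pi_m M_C^{t\bT} \to \bM$, which is natural in~$X$ after
inverting~$p$.  It takes the image of $\pi_m F^s M_C$ into
$V \otimes \xi^s B$.

(b) The cyclotomic Frobenius $\pi_n M_C^{h\bT} \to \pi_n M_C^{t\bT}$ is
bijective for all sufficiently large~$n$.
\end{theorem}

\begin{proof}
By \cite{BMS19}*{1.8, 1.12}, $M_C^{h\bT}$ and $M_C^{t\bT}$ have complete
exhaustive motivic filtrations with weight~$i$ layers
$R\Gamma(\mathcal{N}^{\ge i} A\Omega)\{i\}[2i]$ and
$R\Gamma(A\Omega)\{i\}[2i]$, where $A\{1\} = A\sigma$.  By
\cite{BMS19}*{\S9}, the Frobenius between these layers is an equivalence for
$i \ge \dim X_K$, which gives~(b), and the Adams operation $\psi_{1+p}$ acts
on them as $(1+p)^i$.  Only finitely many weights contribute in each degree.
Hence the motivic spectral sequences degenerate and split up to isogeny,
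compatibly with $\can$ and $G_K$.  By \cite{BMS18}*{4.13, 4.28, 4.34, \S14},
$H^j(A\Omega)\{i\}$ is isogenous to the module $\bM$ associated to
$H^j_{\text{\'et}}(X_{\bar K}, \bQ_p(i))$, compatibly with $\varphi$ and
$G_K$.  This gives the isogeny in~(a).

For the last claim in~(a) we work in one weight at a time.  If
$x = \sigma^{-s} \can(y)$, then
$\varphi(x) = \varphi(\xi)^s \sigma^{-s} \varphi(y)$ lies in
$\varphi(\xi)^s \bM[1/p]$.  Hence
$x \in \xi^s V \otimes A[1/p\varphi^{-1}(\mu)]$, and
$\varphi^{-1}(\mu) = q-1$ is a unit in~$B$.
\end{proof}

\section{Descent}

Let $Q$ be the cofiber of $T \to T_C$.  The following lemma is a form of the
fact that $\cO_K$ has prismatic cohomological dimension one,
cf.~\cite{LW22}.

\begin{lemma} \label{lem:Q}
(a) $Q$ is even, with torsion-free homotopy.

(b) As a $T$-module with $\bT$-action, $Q$ is a retract of a sum of modules
$\Sigma^{2a} T_C$ with $a\ge0$.
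\end{lemma}

\begin{proof}
We first ignore the $\bT$-actions.  As in \cite{KN22}*{4.1} we have
$T' \simeq T \wedge_{HH(\bZ[z])} \bZ[z]$.  The Postnikov sequence
$\Sigma \bZ[z] \to HH(\bZ[z]) \to \bZ[z]$ therefore induces a cofiber sequence
of $T$-modules
\begin{equation} \label{eq:KN}
T \longto T' \longto \Sigma^2 T' \,.
\end{equation}
Call a $T'$-module \emph{free} if it is a sum of modules $\Sigma^{2a} T'$
with $a\ge0$.  Since $T'$ is even, an extension of free modules is free.
The $\cO_K$-module $\cO_C$ has a topological basis containing~$1$, so by
Theorem~\ref{thm:bokstedt}(a) both $T_C$ and $T_C/T'$ are sums of copies
of~$T'$.  Now (a) follows from the cofiber sequence
\begin{equation} \label{eq:Q}
\Sigma^2 T' \longto Q \longto T_C/T' \,.
\end{equation}

Smashing \eqref{eq:KN} with $T'$ gives a sequence that is split by the
multiplication.  Hence
$T' \wedge_T T' \simeq T' \vee \Sigma^2 (T' \wedge_T T')$, and by iteration
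this connective $T'$-module is free.  By \eqref{eq:Q}, $Q \wedge_T T'$ is
free, and therefore so is $Q \wedge_T Q \wedge_T T'$.  It follows that
$\Map_T(Q \wedge_T Q, N)$ is even for each even $p$-complete
$T'$-module~$N$.  Using \eqref{eq:Q} again, we find that
$\Map_T(Q \wedge_T Q, Q)$ is even.

We now restore the actions.  In the cofiber sequence
$$
Q \longto Q \wedge_T T_C \longto Q \wedge_T Q \longto \Sigma Q \,,
$$
the last map is an element of $\pi_{-1} \Map_T(Q \wedge_T Q, Q)^{h\bT}$.
This group is zero by Lemma~\ref{lem:even}, so $Q$ is an equivariant retract
of $Q \wedge_T T_C$.  The latter is non-equivariantly a sum of modules
$\Sigma^{2a} T_C$.  By Lemma~\ref{lem:even} its generators lift to the
homotopy fixed points, so it is also equivariantly such a sum.
\end{proof}

\begin{proposition} \label{prop:descent}
Let $M$ be a bounded below $p$-complete $T$-module with $\bT$-action, and let
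$M_C = M \wedge_T T_C$.  Suppose that $p^c$ annihilates the torsion in
$\pi_* P^0 M_C$.  If a nonzero integer multiple of $y \in \pi_m P^s M_C$ comes
from $\pi_m P^s M$, then so does $p^c y$.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:Q}(b) and \eqref{eq:thom}, $P^s(M \wedge_T Q)$ is a retract
of a completed sum of even suspensions of $P^0 M_C$.  The completion of a
torsion-free group is torsion-free, so $p^c$ annihilates the torsion in
$\pi_m P^s(M \wedge_T Q)$.  The image of $y$ in this group is a torsion
element.  Hence $p^c y$ maps to zero, and comes from $\pi_m P^s M$.
\end{proof}

\section{Rings of integers in $p$-adic fields}

In the Tate spectral sequence for $T$, the only possible differentials go
from $\cO_K t^n$ to $\pi_{2k-1}(T) \, t^{n+k}$, for $k\ge1$.  By
Lemma~\ref{lem:Q}(a), the short exact sequence
$$
0 \to \cO_C u^k \longto \pi_{2k} Q \longto \pi_{2k-1} T \to 0
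$$
embeds $\pi_{2k} Q$ in $C u^k$, and hence embeds $\pi_{2k-1} T$ in
$(C/\cO_C) u^k$.

\begin{theorem} \label{thm:OK}
Let $a \in \cO_K$, $n \in \bZ$ and $k\ge0$.  The class $a t^n$ survives
$d^{2k}$ if and only if
$$
a \ell^n \in A + \xi^{k+1} B \,.
$$
If $k\ge1$ and $a \ell^n = b + \xi^k c$, with $b \in A$ and $c \in B$, then
$d^{2k}(a t^n) = \pm\theta(c) \, u^k t^{n+k}$.
\end{theorem}

\begin{proof}
Let $s = n+k+1$.  Since $P^n T$ is $(2-2n)$-connective,
$\pi_{-2n} P^s T = \pi_{-2n}(F^n T/F^s T)$.  By Lemmas~\ref{lem:even}
and~\ref{lem:Q}(a) there is an exact sequence
$$
0 \to \pi_{-2n} P^s T \longto (A/\xi^{k+1}) \, \sigma^{-n}
	\longto \pi_{-2n} P^s Q
$$
of torsion-free groups, where the middle term is $\pi_{-2n} P^s T_C$.  After
inverting~$p$, the first group becomes $K t^n$.  It maps to the
$G_K$-invariants of $(B/\xi^{k+1}) \sigma^{-n}$, which are
$K \ell^n \sigma^{-n}$.  Reduction modulo $\xi$ shows that $a t^n$ maps to
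$a \ell^n \sigma^{-n}$.  Since the last group is torsion-free, $a t^n$ lies in
$\pi_{-2n} P^s T$ if and only if its image lies in
$(A/\xi^{k+1}) \sigma^{-n}$.  This proves the first claim.

For the second, apply the cofiber sequence
$F^{s-1}/F^s \to P^s \to P^{s-1}$ to $T \to T_C \to Q$.  The class
$b \sigma^{-n} \in \pi_{-2n} P^s T_C$ lifts the image of
$a t^n \in \pi_{-2n} P^{s-1} T$.  Its image in $\pi_{-2n} P^s Q$ therefore lies
in the subgroup $\pi_{2k}(Q) \, t^{n+k}$, and the boundary of this element in
$\pi_{2k-1}(T) \, t^{n+k}$ is $\pm d^{2k}(a t^n)$.  Rationally,
$a \ell^n \sigma^{-n}$ maps to zero in $\pi_{-2n} P^s Q$.  So
$b \sigma^{-n}$ has the same image as $-\xi^k c \sigma^{-n}$, which is
$-\theta(c) u^k t^{n+k}$.
\end{proof}

\begin{remark}
For $n=0$, the rings $\cO_K \cap (A + \xi^{k+1} B)$ and the maps
$a \mapsto \theta(c)$ are those of Colmez's construction of $B_{\dR}^+$ by
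higher derivations \cite{Col12}.
\end{remark}

\section{The integers}

\begin{definition}
Let $n \in \bZ$ and $j\ge0$.  For an odd prime~$p$, let $b_p(n,j)$ be the
least~$b$ such that
$$
p^b \Bigl( \frac{\log(1+y)}{y} \Bigr)^n
$$
has $p$-integral coefficients in degrees $\le (p-1)j$.  Let $b_2(n,j)$ be the
least~$b$ such that
$$
2^b \Bigl( \sum_{i\ge0} \frac{(i!)^2}{(2i+1)!} \, w^i \Bigr)^n
$$
has $2$-integral coefficients in degrees $\le j$.  For $k\ge0$ let
$J(n,k) = \prod_p p^{b_p(n, \lfloor k/p \rfloor)}$.
\end{definition}

\begin{theorem} \label{thm:Z}
In the Tate spectral sequence for $THH(\bZ)$, the only possibly nonzero
differentials are
$$
d^{2k} \colon J(n,k-1) \bZ \cdot t^n \longto \bZ/k \cdot t^{n+k}
$$
for $n \in \bZ$ and $k\ge1$, and the kernel of this differential is
$J(n,k) \bZ \cdot t^n$.  Hence $\hat E^\infty_{-2(n+k), 2k-1}$ is cyclic of
order $k J(n,k-1)/J(n,k)$.
\end{theorem}

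For the proof we introduce power series $w_i \in w\bZ[w]$ and
$g \in \bQ_p[[w]]$, by $w_0 = w$ and
\begin{equation} \label{eq:g}
\begin{aligned}
w_{i+1} &= w_i (p + w_i)^{p-1} \,, & g &= \textstyle\prod_{i\ge0} (1 + w_i/p)
	&& \text{for $p$ odd,} \\
w_{i+1} &= w_i (4 - w_i) \,, & g &= \textstyle\prod_{i\ge0} (1 - w_i/2)
	&& \text{for $p=2$.}
\end{aligned}
\end{equation}
Fix $p$ and~$n$, write $g^n = \sum_i a_i w^i$, and abbreviate
$b(j) = b_p(n,j)$.

\begin{lemma} \label{lem:g}
(a) $b(j) = -\min_{i \le j} v_p(a_i)$.

(b) There is a generator $x$ of $\xi A$ such that $\ell$ is a unit of $A$
times $g(w)$, where $w = (x-p) x^{p-1}$ for $p$ odd and $w = -x^2/(1-x)$ for
$p=2$.

(c) For $p$ odd and $i\ge1$, $b(i) \le b(i-1) + 1 + v_p(i)$.
\end{lemma}

\begin{proof}
Let $p$ be odd, and let $\cF$ be the Lubin--Tate formal group over $\bZ_p$
with $[p](Y) = pY + Y^p$ \cite{LT65}.  Its logarithm is
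$\lim_r [p^r](Y)/p^r = Y g(Y^{p-1})$.  There is a strict isomorphism
$h \in \bZ_p[[y]]$ from the multiplicative formal group to~$\cF$, so
$$
\frac{\log(1+y)}{y} = \frac{h(y)}{y} \cdot g(h(y)^{p-1}) \,.
$$
Multiplication by a unit of $\bZ_p[[y]]$ and substitution of $h$ do not
change the common denominator of a truncated power series.  This gives~(a).
Put $Y = h(q-1)$ and $x = p + Y^{p-1}$ in~$A$.  Then $h(\mu) = [p](Y) = Yx$,
so $x$ is a unit multiple of $\xi$, and $h(\mu)^{p-1} = (x-p) x^{p-1}$.  This
gives~(b).  For (c), let $\gamma = 1+p$ and write
$[\gamma](Y) = \gamma Y U(Y^{p-1})$, with $U \in 1 + w\bZ_p[[w]]$.  The
logarithm takes $[\gamma]$ to multiplication by $\gamma$, so
$$
U(w)^n \cdot g\bigl(\gamma^{p-1} w U(w)^{p-1}\bigr)^n = g(w)^n \,.
$$
Hence $(\gamma^{(p-1)i} - 1) a_i$ is a $\bZ_p$-linear combination of
$a_0, \dots, a_{i-1}$.  The first factor has valuation $1 + v_p(i)$.

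Let $p=2$, and substitute $w = -4\sinh^2(r/2)$.  Then
$1 - w_i/2 = \cosh(2^i r)$, so
$$
g(w) = \lim_i \frac{\sinh(2^i r)}{2^i \sinh r} = \frac{r}{\sinh r}
	= \sum_{i\ge0} \frac{(i!)^2}{(2i+1)!} \, w^i \,.
$$
The limit is $2$-adic, and the last equality is the classical expansion of
$\arcsin(y)/\sqrt{1-y^2}$.  This gives~(a).  For~(b), take $x = \xi = 1+q$
and $r = \log(1-x)$.  Then $w = -x^2/(1-x)$, $\log(1+\mu) = 2r$ and
$\mu = 2(1-x) \sinh r$.
\end{proof}

\begin{lemma} \label{lem:shear}
Substitute for $w$ as in Lemma~\ref{lem:g}(b), and write
$g(w)^n = \sum_l c_l x^l$ in $\bQ_p[[x]]$.  Then
$-\min_{l \le k} v_p(c_l) = b(\lfloor k/p \rfloor)$.
\end{lemma}

\begin{proof}
For $p=2$ this holds because $w$ is $x^2$ times a unit of $\bZ_2[[x]]$.  For
$p$ odd,
$$
c_l = \sum_i a_i \binom{i}{r} (-p)^r
\qquad\text{where $r = pi - l \ge 0$.}
$$
Let $j = \lfloor l/p \rfloor$.  A term with $i = j$ only occurs for $l = pj$,
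and then equals~$a_j$.  The other terms have $i = j+d$ with $d\ge1$, and
$r \ge p(d-1)+1 \ge d$.  By Lemma~\ref{lem:g}(c),
$v_p(a_i) \ge -b(j) - d - v_p(i!/j!)$.  Since $r \ge d$, the integer
$r! \binom{i}{r}$ is divisible by $i!/j!$.  Using $v_p(r!) \le (r-1)/2$, we
see that the term has valuation at least
$$
-b(j) - d + r - v_p(r!) \ \ge\ -b(j) - d + 1 + (r-1)/2 \ \ge\ -b(j) \,.
$$
The last inequality is strict if $l = pj$, since then $r = pd$.  Hence
$v_p(c_l) \ge -b(\lfloor l/p \rfloor)$ for all~$l$, and $v_p(c_{pj}) = -b(j)$
whenever $v_p(a_j) = -b(j)$.  The lemma follows by choosing $j \le k/p$ with
$v_p(a_j)$ minimal.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Z}]
For degree reasons, all differentials go from row~$0$ to an odd row, and the
group $\bZ/k \cdot t^{n+k}$ can only be hit by $d^{2k}$.  This group is the
sum of its $p$-completions.  By naturality and induction on~$k$, a class
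$a t^n$ survives $d^{2k}$ if and only if it does so in the spectral sequence
for $THH(\bZ_p; \bZ_p)$ for every~$p$.  By Theorem~\ref{thm:OK} and
Lemmas~\ref{lem:g}(b) and~\ref{lem:saturated}, this happens at~$p$ precisely
when $a c_l \in \bZ_p$ for all $l \le k$.  By Lemma~\ref{lem:shear}, this
means that $v_p(a) \ge b_p(n, \lfloor k/p \rfloor)$.
\end{proof}

\begin{proposition} \label{prop:explicit}
(a) The class $t^n$ survives $d^{2k}$ if and only if
$v_p(n) \ge j + v_p(j)$ for all primes~$p$ and all $1 \le j \le k/p$.

(b) $b_p(1,j) = \lfloor \log_p((p-1)j + 1) \rfloor$ and $b_p(-1,j) = j$.

(c) For $n \ne 0$ we have $\hat E^\infty_{-2n,0} = 0$ and
$RE^\infty_{-2n,0} \cong \hat\bZ/\bZ$.  Moreover $TP_{-2n}(\bZ) = 0$, and the
intersection of the filtration of $TP_{-2n-1}(\bZ)$ is $\hat\bZ/\bZ$.
\end{proposition}

\begin{proof}
(a) Assume $n \ne 0$, and let $j$ be minimal with $j + v_p(j) > v_p(n)$.  Then
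$j \le v_p(n) + 1 \le p^{v_p(n)}$, so $v_p\binom{n}{i} = v_p(n) - v_p(i)$ for
$1 \le i \le j$.  Hence $\binom{n}{i} p^{-i}$ is $p$-integral for $i<j$, but
not for $i=j$.  The linear coefficient of $w_i$ is divisible by~$p$ for
$i\ge1$.  Expanding the $n$-th power of each factor in \eqref{eq:g}, we find
that $g^n$ is integral in degrees $<j$, and that $a_j$ is congruent modulo
$\bZ_p$ to a unit times $\binom{n}{j} p^{-j}$.

(b) The first formula is read off from the definition, using that
$v_2\binom{2i}{i}$ is the binary digit sum of~$i$.  The second follows from
$g(pw) \equiv 1 \pm w \bmod p$.

(c) The series $g$ converges on the open unit disc and has infinitely many
zeros there.  Hence $g^n$ has unbounded coefficients, by Weierstrass
preparation if $n>0$, and because it has poles if $n<0$.  So $b_p(n,j)$ is
unbounded for each~$p$, and the groups $J(n,k)\bZ$ are cofinal among the
subgroups of finite index in~$\bZ$.  Thus $\lim_k J(n,k)\bZ = 0$ and
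$\Rlim_k J(n,k)\bZ \cong \hat\bZ/\bZ$.  The last two claims follow from the
Milnor sequence for the tower $P^s THH(\bZ)$, whose odd homotopy groups are
finite.
\end{proof}

\begin{remark}
The numbers $\max_j (j + v_p(j))$ in (a) are, with a different range of~$j$,
the exponents of the Atiyah--Todd numbers \cite{AT60}.  The denominators of
$(\log(1+y)/y)^n$ are familiar from the same source, as $K$-theoretic
obstructions for complex Stiefel manifolds.  By (c), the integral spectral
sequence converges conditionally but not strongly, in the sense of
\cite{Boa99}.
\end{remark}

\section{Smooth and proper schemes}

Let $X$ be smooth and proper over $\cO_K$, and let $M = THH(X; \bZ_p)$, so
that $M \wedge_T T_C \simeq THH(X_{\cO_C}; \bZ_p) = M_C$.  Fix $m \in \bZ$,
and let $V$, $D$, $\fN$ and $\bM$ be as in Theorem~\ref{thm:BMS}.  In
Lemma~\ref{lem:iota} we construct a natural filtered isomorphism
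$HP_m(X_K) \cong D_K$, which we use to identify these two groups.

\begin{definition}
For $\alpha \in D_K \setminus D$, let $\br(\alpha)$ be the largest $r\ge0$ such
that the ramification group $G_{K_0}^r$, in the upper numbering, moves
$\alpha \in D \otimes_{K_0} \bar K$.  For $0 \ne \alpha \in D$, let
$\nu(\alpha)$ be the largest slope of $\varphi$ for which the isoclinic
component of $\alpha$ is nonzero.
\end{definition}

\begin{theorem} \label{thm:growth}
Let $\alpha \in HP_m(X_K)$ be nonzero.

(a) If $\alpha \notin D$, then $\limsup_s o_s(\alpha)/s = 1 + \br(\alpha)$.

(b) If $\alpha \in D$, and $j\ge1$ is minimal with
$\varphi^{-j}\alpha \notin \Fil^0 D_K$, then
$\limsup_s o_s(\alpha)/s = p^{-j}$.

(c) If $\alpha \in D$ and $\varphi^{-j}\alpha \in \Fil^0 D_K$ for all $j\ge1$,
then $\nu(\alpha) \ge 0$ and $o_s(\alpha) = \nu(\alpha) \log_p s + O(1)$.
\end{theorem}

\begin{theorem} \label{thm:tate}
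The image of $TP_m(X; \bZ_p)[1/p] \to HP_m(X_K)$ is $D_{\cris}(V^{I_K})$.  In
total degree~$m$ of the Tate spectral sequence for $THH(X; \bZ_p)$, the group
of infinite cycles is finite in each nonzero filtration, and is rationally
isomorphic to $D_{\cris}(V^{I_K})$ in filtration zero.
\end{theorem}

\begin{lemma} \label{lem:bounded}
(a) There are integers $s_0$, $h$ and $c$, and a submodule $\cL$ with
$p^c \xi^h \bM \subset \cL \subset \bM$, such that for $l\ge0$ the groups
$\pi_m P^{s_0+l} M_C$ and $\bM/\xi^l \cL$ are linked by a zigzag of two maps
whose kernels and cokernels are annihilated by $p^c$.  These maps are
$G_K$-equivariant, and compatible as $l$ varies.

(b) A single power of $p$ annihilates all torsion in $\pi_* P^0 M_C$.
\end{lemma}

\begin{proof}
We first consider one group $\pi_n P^s M_C$.  It has a finite filtration by
subquotients of the homotopy groups of $M_C$, so it is annihilated by a power
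of~$\xi$.  It also has bounded $p$-torsion.  Indeed, by Lemma~\ref{lem:even},
$T_C$ is equivariantly a sum of copies of $T'$, so $M_C$ is a sum of copies of
$M \wedge_T T'$.  The homotopy groups of $M \wedge_T T'$ are finitely generated
over $\bZ_p$, as in Lemma~\ref{lem:finite}.

(a) Choose $s_0$ so that Theorem~\ref{thm:BMS}(b) holds for
$n \ge m-1+2s_0$.  In these degrees $\pi_n M_C^{h\bT}$ is isogenous to a finite
free $A$-module, and multiplication by~$u$ is bijective, since
$\varphi(u) = \sigma$.  For $s = s_0+l$, consider the exact sequence
$$
\pi_m F^s M_C \overset{f}\longto \pi_m M_C^{t\bT} \longto \pi_m P^s M_C
	\longto \pi_{m-1} F^s M_C \overset{f'}\longto \pi_{m-1} M_C^{t\bT} \,.
$$
The kernel of $f'$ consists of $\xi$-power torsion.  By \eqref{eq:thom}, the
source of $f'$ is independent of~$l$ up to isomorphism, and is isogenous to a
free module.  So the kernel is annihilated by a fixed power of~$p$.  Since
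$\can(u) = \xi\sigma$, the image of $f$ is $\xi^l$ times its image for $l=0$.
Let $\cL \subset \bM$ be the image of $\pi_m F^{s_0} M_C$.  The zigzag is then
$\pi_m P^s M_C \leftarrow \operatorname{Cok}(f) \to \bM/\xi^l \cL$.  The case
$l=0$ shows that $\bM/\cL$ is annihilated by some $p^c \xi^h$, and that it has
bounded $p$-torsion.

(b) In the exact sequence
$$
0 \to \bM/\cL \overset{\xi^l}\longto \bM/\xi^l \cL \longto \bM/\xi^l \bM \to 0
$$
the last term is torsion-free.  Hence the torsion in $\pi_m P^s M_C$ is bounded
uniformly for $s \ge s_0$.  Only finitely many of the groups with $s < s_0$ are
nonzero.  Now apply this for $m=0$ and $m=1$, and use \eqref{eq:thom}.
\end{proof}

By Lemmas~\ref{lem:finite} and~\ref{lem:bounded}(a), the map $M \to M_C$
induces a natural homomorphism
$$
\iota \colon HP_m(X_K) = \lim_s \bigl( \pi_m P^s M[1/p] \bigr)
	\longto \lim_s \bigl( \pi_m P^s M_C[1/p] \bigr) = \bM \otimes_A B \,.
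$$
We filter $HP_m(X_K)$ by the images of the groups $\pi_m F^s HH(X_K/K)$.

\begin{lemma} \label{lem:iota}
The map $\iota$ is a $K$-linear filtered isomorphism onto $D_K$.  Moreover,
$\pi_m P^s M[1/p] \to \pi_m P^s M_C[1/p]$ is injective for large~$s$.
\end{lemma}

\begin{proof}
Composition with $M_C \to HH(X_{\cO_C}/\cO_C)$ gives the base change map
$HP_m(X_K) \to HP_m(X_C)$.  This proves the injectivity claims.  At each stage
$\iota$ is linear over $\pi_0(F^0 T/F^r T)[1/p] = K$ for large~$r$, and this
field maps to $B/\xi^r$ by the usual embedding, as in the proof of
Theorem~\ref{thm:OK}.  The image of $\iota$ is $G_K$-invariant, so it lies in
$D_K$.

A class in the $s$-th filtration vanishes in $\pi_m P^s M_C[1/p]$.  Its image
under $\iota$ is therefore a $\xi$-adic limit of classes coming from
$\pi_m F^s M_C[1/p]$, and lies in $\Fil^s D_K$ by Theorem~\ref{thm:BMS}(a).
The Tate spectral sequence for $HH(X_K/K)$ collapses, by Hodge theory, so the
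$s$-th filtration quotient of $HP_m(X_K)$ is
$$
HH_{m+2s}(X_K/K) \cong \bigoplus_i H^{i-m-s}(X_K, \Omega^{i+s}) \,.
$$
By the de~Rham comparison theorem this has the same dimension as
$\Fil^s D_K/\Fil^{s+1} D_K$.  Hence $\iota$ is a filtered isomorphism.
\end{proof}

Choose a basis of $\fN$.  By Theorem~\ref{thm:kisin}(b), each
$\alpha \in D_K$ lies in the $E$-adic completion of $\fN[1/p]$.  It has a unique
expansion
$$
\alpha = \sum_{n\ge0} c_n E^n \,,
$$
where $c_n$ is a vector of polynomials in $K_0[z]$ of degree $<e$.  Let
$v_p(c_n)$ be the least valuation of their coefficients, and put
$\tilde o_s(\alpha) = \max_{n<s} (-v_p(c_n))$.

\begin{lemma} \label{lem:compare}
For all large~$s$,
$\tilde o_{s-s_0}(\alpha) - O(1) \le o_s(\alpha)
\le \tilde o_{s-s_0+h}(\alpha) + O(1)$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:saturated}, $\tilde o_l(\alpha)$ is the least $a$ with
$p^a \alpha \in \bM + \xi^l (\bM \otimes_A B)$.  By Lemma~\ref{lem:bounded}(a),
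the least~$a$ such that $p^a \alpha$ comes from $\pi_m P^s M_C$ therefore lies
between $\tilde o_{s-s_0}(\alpha)$ and $\tilde o_{s-s_0+h}(\alpha)$, up to a
bounded error.  This number is at most $o_s(\alpha)$.  By
Proposition~\ref{prop:descent}, Lemma~\ref{lem:bounded}(b) and the injectivity
in Lemma~\ref{lem:iota}, it is at least $o_s(\alpha) - O(1)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:growth}]
By Lemma~\ref{lem:compare} we may replace $o_s$ with $\tilde o_s$.  For rational
$c>0$ let $U_c$ be the affinoid $\{ z \mid v_p(E(z)) \ge c \}$.  The map $E$
makes $U_c$ finite and free over a disc, with basis $1, z, \dots, z^{e-1}$.
Hence $\alpha$ extends to an analytic section of $\fN$ over $U_c$ if and only if
$v_p(c_n) + cn \to \infty$.  It follows that $\limsup_s \tilde o_s(\alpha)/s$ is
the infimum of the $c>0$ for which $\alpha$ extends.  Each geometric component
of $U_c$ contains a root of~$E$, so such an extension is unique.  At the zeros
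of $\varphi^j(E)$ we have $v_p(E(z)) = p^{-j}$.

(a) For $c\ge1$ the function $\lambda$ has no zeros on $U_c$, so $\fN$ restricts
to $D \otimes_{K_0} \cO_{U_c}$.  For each $K_0$-embedding
$\tau \colon K \to \bar K$, the germ of $\alpha$ at the root $\tau(\varpi)$ is
the constant $\tau(\alpha) \in D \otimes_{K_0} \bar K$.  So $\alpha$ extends if
and only if these constants agree for roots in the same geometric component of
$U_c$.  By the definition of the upper numbering, two roots lie in the same
component if and only if they lie in the same orbit of $G_{K_0}^{c-1}$,
see \cite{Del84}*{Appendice}.  Thus $\alpha$ extends precisely when
$c - 1 > \br(\alpha)$.

(b) By Theorem~\ref{thm:kisin}(b), $\alpha$ is meromorphic on the whole open
disc, and $U_c$ avoids its poles precisely when $c > p^{-j}$.

(c) The $K_0$-span $D'$ of the classes $\varphi^{-j}\alpha$, for $j\ge1$, is
finite dimensional and stable under $\varphi^{-1}$.  It is therefore stable
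under $\varphi$, and contains $\alpha$.  By Theorem~\ref{thm:kisin}(b),
$D' \subset \fN \otimes_{\fS} \cH$.  For $\rho>0$ let $v^\rho$ be the Gauss
valuation on $\cH$ with $v^\rho(z) = \rho$, extended to vectors by taking the
minimum.  It is non-decreasing in~$\rho$, and
$v^\rho(\varphi f) = v^{p\rho}(f)$ for $f \in \cH$.  Let $\rho_0 = 1/pe$.  For
$\rho \le \rho_0$ we have $v^\rho(\varphi(E)) = pe\rho$.  The matrix of $\varphi$
on $\fN$ and its inverse have entries in $\fS[1/\varphi(E)]$, so
$$
v^\rho(\varphi\beta) = v^{p\rho}(\beta) + O(\rho)
$$
uniformly in $0 \ne \beta \in D'$.  Iterating, and summing a geometric series, we
get
$$
v^{\rho/p^j}(\alpha) = v^\rho(\varphi^{-j}\alpha) + O(1)
$$
uniformly for $\rho_0/p \le \rho \le \rho_0$ and $j\ge0$.  For $\rho$ in this
interval, the $v^\rho$ define uniformly equivalent norms on $D'$.  By the slope
decomposition, the right hand side is $-\nu j + O(1)$, where
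$\nu = \nu(\alpha)$.  Hence $v^\rho(\alpha) = -\nu \log_p(1/\rho) + O(1)$ as
$\rho \to 0$, and $\nu \ge 0$ by monotonicity.

For $\rho < 1/e$, the polynomials $z^i E^n$ with $0 \le i < e$ have distinct
dominant monomials $z^{i+en}$, so they are orthogonal for $v^\rho$.  Putting
$\delta = e\rho$, we conclude that there is a constant~$b$ with
\begin{equation} \label{eq:legendre}
\Bigl| \, \min_n \bigl( v_p(c_n) + n\delta \bigr)
	+ \nu \log_p(1/\delta) \, \Bigr| \le b
\end{equation}
for all small $\delta>0$.  Taking $\delta = 1/n$ gives
$v_p(c_n) \ge -\nu \log_p n - b - 1$ for large~$n$, so
$\tilde o_s(\alpha) \le \nu \log_p s + O(1)$.

For the lower bound, fix $N \ge \max(1, 2\nu)$ with
$N > \nu \log_p N + 2b + 1$, and take $\delta = N/s$ with $s$ large.  For
$n \ge s$ the previous estimate gives
$$
v_p(c_n) + n\delta \ \ge\ -\nu \log_p s - b - 1 + N
	\ >\ -\nu \log_p(s/N) + b \,.
$$
By \eqref{eq:legendre} the minimum is therefore attained at some $n<s$.  For
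this~$n$ we have $-v_p(c_n) \ge \nu \log_p(s/N) - b$, so
$\tilde o_s(\alpha) \ge \nu \log_p s - O(1)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tate}]
By Lemma~\ref{lem:finite}(b), a nonzero class $\alpha$ lies in the image if and
only if $o_s(\alpha)$ is bounded.  By Theorem~\ref{thm:growth}, this means that
we are in case~(c) with $\nu(\alpha) = 0$.  Every nonzero element of the space
$D'$ above is then in case~(c), so $D'$ has no negative slopes.  Hence $D'$ is a
Frobenius submodule of slope zero, contained in $\Fil^0 D_K$.  Let $\breve K_0$
be the completed maximal unramified extension of $K_0$.  The space
$(D' \otimes_{K_0} \breve K_0)^{\varphi=1}$ spans
$D' \otimes_{K_0} \breve K_0$.  It is fixed by $I_K$, and is contained in
$\Fil^0(D \otimes_{K_0} B_{\cris})^{\varphi=1} = V$.  Thus $\alpha$ lies in
$$
(V^{I_K} \otimes \breve K_0)^{G_K} = D_{\cris}(V^{I_K}) \,.
$$
Conversely, this space is a Frobenius submodule of slope zero, is contained in
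$\Fil^0 D_K$, and meets $\Fil^1 D_K$ trivially.  This proves the first claim.

By compactness, the infinite cycles in filtration $-2n$ are the images of the
classes in $\pi_m F^n M$.  A class in $TP_m(X; \bZ_p)$ has a nonzero multiple
coming from $\pi_m F^n M$ if and only if it vanishes in $\pi_m P^n M[1/p]$,
that is, if and only if its image lies in $\Fil^n D_K$.  So the infinite cycles
are rationally the $n$-th filtration quotient of $D_{\cris}(V^{I_K})$, which is
zero for $n \ne 0$.
\end{proof}

\section{Examples}

\begin{example}
By Proposition~\ref{prop:explicit}(b), the differential $d^{2k}$ on the
surviving multiples of~$t$ has a nonzero $p$-primary part exactly when
$k = p + p^2 + \dots + p^i$ for some $i\ge1$, and this part has order~$p$.  On
the multiples of $t^{-1}$, the order of the image of $d^{2k}$ is the product of
the primes dividing~$k$.  At $p=2$ we have
$g^2 = 1 + w/3 + 17w^2/180 + \cdots$, so $J(2,3) = 3$ and $J(2,4) = 12$.  Thus
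$d^8(3t^2)$ generates $\bZ/4 \cdot t^6$.  Theorem~\ref{thm:growth}, for
$X = \Spec \bZ_p$ and $V = \bQ_p(-n)$, shows that
$b_p(n,j) = n \log_p j + O(1)$ for $n\ge0$, while $\limsup_j b_p(n,j)/j = 1$ for
$n<0$.
\end{example}

\begin{example}
Let $F$ be a number field.  By \cite{LM00} and the Milnor sequence,
$TP_{-2n}(\cO_F)$ is the group of infinite cycles in $\cO_F \, t^n$.  Apply
Theorem~\ref{thm:tate} to each completion of $\cO_F$.  For $n \ne 0$ there are
no nonzero infinite cycles.  For $n=0$, an infinite cycle generates an extension
of $\bQ$ that is unramified at all primes.  By Minkowski's theorem,
$$
TP_0(\cO_F) = \bZ \,,
$$
and all other even groups vanish.
\end{example}

\begin{example}
Let $X$ be an elliptic curve over $\bZ_p$.  For $m=-1$ we have
$D = H^1_{\dR}(X_{\bQ_p})$ and $\Fil^0 D = D$.  If the reduction is
supersingular, then $o_s(\alpha) = \frac12 \log_p s + O(1)$ for each
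$\alpha \ne 0$.  If it is ordinary, then $o_s$ is bounded on each class in the
unit root line, and is $\log_p s + O(1)$ on all other classes.  For $m=1$, the
line $\Fil^0 D$ is spanned by the invariant differential~$\omega$.  A nonzero
multiple of $\omega$ lifts to $TP_1(X; \bZ_p)$ if and only if $\omega$ is an
eigenvector of $\varphi$.  This happens exactly when $X$ has ordinary reduction
and is isogenous to the Serre--Tate canonical lift.
\end{example}

\begin{example} \label{ex:CM}
Let $F$ be a Galois number field.  Let $X$ be an abelian variety over $F$, with
complex multiplication of type $\Phi$ by a field $L$ of degree $2\dim X$.
Assume that the complex multiplication is defined over~$F$, and that $F$
contains all conjugates of~$L$.  Then $H^*_{\dR}(X)$ is a sum of lines $F e_S$,
indexed by the sets $S$ of embeddings $L \to F$, on which the endomorphisms act
by the distinct characters $\prod_{\tau \in S} \tau$.  The group $HP_m(X)$ is
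spanned by the $e_S$ with $|S| = 2i-m$ for some~$i$, and $e_S$ has Hodge
filtration $|S \cap \Phi| - i$.

Let $\fp$ be a prime of good reduction that is unramified over $\bQ$, with
Frobenius element $\gamma \in \Gal(F/\bQ)$.  Say that $\alpha \in HP_m(X)$
\emph{survives at $\fp$} if a nonzero multiple lifts to $TP_m(-; \bZ_p)$ of the
smooth model over $\cO_{F_\fp}$.  By naturality of $\iota$, the semilinear map
$\varphi$ takes the line of $e_S$ to the line of $e_{\gamma S}$, and
$D_{\cris}(V^{I_K})$ is a sum of such lines.  The lines in one $\gamma$-orbit
span a direct summand of the filtered Frobenius module~$D$.  The corresponding
crystalline representation is unramified exactly when all these lines have Hodge
filtration zero.  By Theorem~\ref{thm:tate}, $\alpha = \sum_S \alpha_S e_S$
survives at $\fp$ if and only if $|\gamma^j S \cap \Phi| = i$ for all~$j$,
whenever $\alpha_S \ne 0$.

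By the Chebotarev density theorem, $\alpha$ survives at almost all primes if and
only if
$$
|\gamma S \cap \Phi| = i
\qquad\text{for all $\gamma \in \Gal(F/\bQ)$,}
$$
whenever $\alpha_S \ne 0$.  Taking $\gamma$ to be the identity and a complex
conjugation forces $|S| = 2i$, so no nonzero class survives at almost all primes
unless $m=0$.  For $m=0$ the displayed condition is Pohlmann's criterion
\cite{Poh68} for $e_S$ to lie in the complex span of the Hodge classes.  We do
not know whether the analogous statement holds for every smooth projective
variety over a number field.
\end{example}

\end{document}
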